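\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sinc}{sinc}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{An automorphic Fekete--Szeg\H{o} theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl law for level one cusp forms of $\GL_n$ over $\Q$ in which the spectral parameters stay bounded and $n$ tends to infinity. For a sufficiently dilated smooth probability measure $\nu$, the number of forms whose parameters are distributed according to $\nu$, and whose Satake parameters equidistribute, is $\exp(\frac12\Sigma(\nu)n^2+o(n^2))$, where $\Sigma$ is an explicit logarithmic energy. It follows that the number of forms with parameters in a large compact set is governed by its capacity divided by $2\pi$. This is the quantity which appears in Chenevier's automorphic Hermite--Minkowski theorem. The corresponding upper bound is also proved for algebraic representations of large motivic weight.
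\end{abstract}

\maketitle

\section{Introduction}

Fekete showed that a compact subset of $\R$ of capacity $<1$ contains only finitely many complete sets of conjugate algebraic integers. The theorems of Fekete--Szeg\H{o} \cite{FS} and Robinson give the converse, and Smith \cite{Sm} has described the possible limiting distributions of the conjugates. Likewise, the discriminant bounds of Minkowski and Odlyzko have a counterpart in the towers of Golod and Shafarevich.

Chenevier \cite{Ch} found an automorphic theorem of the first kind. There are only finitely many cuspidal algebraic representations of $\GL_n$ over $\Q$, with $n$ varying, of given conductor and with weights in $\{0,\dots,w\}$, provided $w\le 23$. Under GRH his condition becomes $\frac{\Gamma'}{\Gamma}(1+w)<\log 8\pi$. This says roughly that the capacity $w/4$ of $[0,w]$ is less than $2\pi$. He asks for a reason behind this finiteness, for what happens above the threshold, and for variants without algebraicity.

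In this paper we prove a theorem of the second kind, with an exact growth rate. We do not decide whether finiteness persists for \emph{algebraic} representations when $w\ge25$, a problem recorded as open in \cite{Pa}. For those we only obtain an upper bound.

\subsection{Statements}
By a \emph{Maass form of rank $n$} we mean a unitary cuspidal automorphic representation $\pi$ of $\GL_n$ over $\Q$ which is spherical at all places. Its \emph{parameters} $t_1,\dots,t_n$ are defined by $L_\infty(s,\pi)=\prod_j\Gamma_\R(s+it_j)$, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. They form a multiset stable under complex conjugation, and $|\Im t_j|<1/2$. We denote by $\lambda_\pi(p^k)$ the trace of the $k$-th power of the Satake parameter at $p$. A \emph{twist} of $\pi$ is a representation $\pi\otimes|\det|^{iu}$ with $u\in\R$.

For $K\subset\R$ compact, let $N_n(K)$ be the number, up to twist, of Maass forms of rank $n$ with $\Re t_j\in K$ for all $j$. Denote by $\capa K$ the logarithmic capacity of $K$.

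\begin{thmintro}\label{A}
Let $K$ be a finite union of compact intervals of positive length. Then
$$\lim_{T\to\infty}\ \limsup_{n\to\infty}\ \Big|\frac2{n^2}\log N_n(TK)-\log\frac{T\capa K}{2\pi}\Big|=0.$$
\end{thmintro}

For instance, if $T$ is large and fixed, then for \emph{every} large $n$ there are about $(T/4\pi)^{n^2/2}$ forms with all parameters in $[-T,T]$, in the logarithmic sense of the theorem.

The lower bound comes from a finer law, which is exact for each fixed dilation. For a probability measure $\nu$ on $\R$ set
$$\Sigma(\nu)=\iint\log k(t-t')\,d\nu(t)\,d\nu(t'),\qquad k(t)=\frac t{2\pi}\tanh\frac{\pi t}2 .$$
We say that $\pi$ is \emph{$\varepsilon$-close to $\nu$} if:
\begin{itemize}
\item[(a)] each $t_j$ is at distance $\le\varepsilon$ from $\supp\nu$;
\item[(b)] $|\frac1n\sum_jt_j^m-\int t^md\nu|\le\varepsilon$ for $1\le m\le1/\varepsilon$;
\item[(c)] $|\lambda_\pi(q)|\le\varepsilon n$ for all prime powers $q\le1/\varepsilon$.
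\end{itemize}
Condition (c) prescribes the uniform distribution on the circle at the finite places. Let $N_n(\nu,\varepsilon)$ be the number, up to twist, of Maass forms of rank $n$ which are $\varepsilon$-close to $\nu$. Our main result is the following.

\begin{thmintro}\label{B}
Let $\varrho$ be a smooth, compactly supported probability density on $\R$. There is $T_0$ such that for $T\ge T_0$ the measure $\nu=T^{-1}\varrho(t/T)\,dt$ satisfies
$$\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\ \Big|\frac2{n^2}\log N_n(\nu,\varepsilon)-\Sigma(\nu)\Big|=0.$$
\end{thmintro}

The forms are counted without weights, and no hypothesis on zeros or on temperedness is made. In the setting of \cite{Ch} we get the following bound.

\begin{thmintro}\label{C}
Let $A_n(w)$ be the number of cuspidal algebraic representations of $\GL_n$ over $\Q$ of conductor $1$ with weights in $\{0,\dots,w\}$. Then, as $w\to\infty$,
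$$\limsup_{n\to\infty}\frac2{n^2}\log A_n(w)\le\log\frac w{8\pi}+o(1).$$
\end{thmintro}

\subsection{Ideas of the proofs and organization of the paper}
The Kuznetsov formula has no Kloosterman terms for test functions of the form $\prod_{i<l}K_{i(t_i-t_l)/2}(x)$ times a Paley--Wiener multiplier (\S\ref{arch}). For a suitable multiplier, its geometric side is the partition function of a gas of $n$ particles with equilibrium measure $\nu$. The analysis of this gas rests on the definiteness of a quadratic form (\S\ref{gas}).

Two obstacles separate this from a count of cusp forms. First, the harmonic weights could be exponentially large, because of Siegel zeros. We exclude this for typical forms by controlling Hecke eigenvalues at primes of size $e^{\sqrt n}$. Second, the Eisenstein series could carry most of the mass, since no good lower bound for $L(1,\pi\times\pi')$ is known. We use a positivity argument to show that an isobaric sum can be split in two at small cost, with exceptions which are few (\S\ref{RS}). Theorem~\ref{B} is proved in \S\ref{main}. The upper bounds in Theorems~\ref{A} and~\ref{C} come from a rank computation in the Rankin--Selberg functional equation (\S\ref{compl}).

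\subsection{Earlier work}
For fixed $n$ and growing parameters, Weyl's law is due to M\"uller \cite{Mu}; see also \cite{LV,LM}, and \cite{BM} for the count by analytic conductor. In large rank, Miller \cite{Mi} obtained non-existence results from the explicit formula. Level one forms of large rank are constructed in \cite{BCG}, but their parameters grow with $n$. Class field towers give bounded parameters, but exponentially large conductors. We have not found in the literature a count of level one forms with bounded parameters as $n\to\infty$.

Several of our tools have well-known ancestors. The vanishing of Kloosterman terms for test functions of restricted support is used in \cite{Bl,Ja}. The contour shift in \S\ref{arch} is Helgason's. The large deviation arguments are those of random matrix theory \cite[\S2.6]{AGZ}. Section~\ref{RS} develops the Landau--Page argument, and \S\ref{compl} is a relative of the large sieve of \cite{DK}.

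\subsection{Conventions}
In \S\S\ref{gas}--\ref{main} we fix $\varrho$, and rescale so that $\supp\varrho\subset\,]-1,1[$. The number $T$ is large in terms of $\varrho$, and we set
$$L=\log T,\qquad\eta=1/\log L .$$
The constants $C,c>0$ depend at most on $\varrho$. The symbol $o(\cdot)$ refers to $n\to\infty$ with $T$ fixed, and $o_\varepsilon(1)$ tends to $0$ when $n\to\infty$ and then $\varepsilon\to0$. An entire function $h$ on $\C^n$ has \emph{type} $\tau$ if $|h(t)|e^{-\tau\sum|\Im t_j|}$ is bounded by a polynomial in $|t|$.

\section{A quadratic form and a gas}\label{gas}

\subsection{Multipliers}
\begin{lemma}\label{mult}
Let $\kappa,m\ge1$, and let $W$ be a $C^2$ function on $[-24T,24T]$ with $|W|\le\kappa T$, $|W'|\le\kappa$ and $|W''|\le\kappa/T$. There is a finite sum $g=\sum_se_s$ of squares of real entire functions, of type $C\kappa m$, with $|e_s(t)|\ge e_s(\Re t)$, such that on the real line
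$$g\ge c_\kappa e^{mW}\ \ (|t|\le4T),\quad g\le Ce^{mW}\ \ (|t|\le24T),\quad g\le(T/|t|)^{\kappa mT}\ \ (|t|\ge24T).$$
\end{lemma}

\begin{proof}
Let $N$ be the least even integer $\ge1000\kappa mT$, and let $s$ run over a grid of mesh $\sqrt{T/m}$ in $[-4T,4T]$. With $v=t-s$ and $\sinc x=\sin x/x$, put
$$e_s(t)=e^{mW(s)}\Big(1+\frac{mW'(s)v}N\Big)^N\sinc\Big(\frac v{10T}\Big)^{2N}.$$
We have $(1+x)^2\le e^{2x+x^2}$ on $\R$, and $\sinc x\le e^{-x^2/6}$ on $[-3,3]$. Taylor's formula thus gives $e_s(t)\le\exp(mW(t)-2m\kappa v^2/T)$ for $|t|\le24T$. It also gives $e_s(t)\ge c_\kappa e^{mW(t)}$ for $|v|\le\sqrt{T/m}$. For $|t|\ge24T$ we have $e_s(t)\le e^{m\kappa T}(7T/|t|)^N$. Summing over $s$ proves the three bounds. The inequality $|e_s(t)|\ge e_s(\Re t)$ follows from the product formula for $\sinc$.
\end{proof}

\subsection{The pair interaction}
For $\Re\alpha\ge0$, one integration by parts in Basset's integral gives
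\begin{equation}\label{basset}
|K_\alpha(x)|\le|2\alpha+1|\,|\Gamma(\alpha+\tfrac12)|\,(2/x)^{\Re\alpha}/x .
\end{equation}
Hence, for $x=2\pi Y$, the even entire functions $\phi(t)=K_{it/2}(x)$ and $\phi(t)=K'_{it/2}(x)$ satisfy
\begin{equation}\label{PW}
|\phi(t)|\le C_\phi(1+|t|)^3\,|\Gamma_\R(it)|\,Y^{-\Re(it)/2}\qquad(\Re(it)\ge0).
\end{equation}
Set
$$\varphi(t)=K_{it/2}(4T)/K_0(4T),\qquad w(t)=\varphi(t)^2\cosh(\pi t/2).$$
If $\varphi(\gamma)=0$, then $\gamma^2/4$ is a Dirichlet eigenvalue of $-d^2/du^2+e^{2u}$ on $u>\log4T$. So $\varphi(t)=\prod(1-t^2/\gamma^2)$ with real $\gamma>8T$. The formula $K_{it/2}(x)=\int_0^\infty e^{-x\cosh u}\cos(tu/2)\,du$ gives $2\sum\gamma^{-2}=-\varphi''(0)\le1/16T$. It follows that $2\log\varphi$ agrees on $[-4T,4T]$ with an even function $R\in C^2(\R)$ satisfying
$$-1/2T\le R''\le0.$$

Fix a large absolute constant $C_0$. Define $\bar w=w$ on $[-4T,4T]$, and $\bar w(t)=w(4T)(|t|/4T)^{C_0T}$ elsewhere. Then $\log\bar w$ is $C$-Lipschitz. We have $w\le\bar w$: on $[4T,8T]$ the function $\varphi$ decreases, and beyond we use \eqref{basset}. Apply Lemma~\ref{mult} with $m=1$ to the two functions $R\pm\pi t/2$, and add the results. This gives a real entire function $\beta$ of type $C$ with
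\begin{equation}\label{beta}
0\le\beta\le C\bar w\ \text{ on }\R,\qquad\beta\ge2w\ \text{ on }[-4T,4T].
\end{equation}

Put $S=\log(\bar wk)$. On $[-4T,4T]$ we have $S=s+R$, where
$$s(t)=\frac{\pi|t|}2+\log|t|+\log(1-e^{-\pi|t|})-\log4\pi .$$

\subsection{The energy}
Let $J=\,]-2T,2T[$. Choose a large constant $C_2$, and then a much larger constant $C_1$. Let $b\ge0$ be a smooth function whose zero set is $\supp\varrho$, and which equals $C_1$ outside $]-2,2[$. The function
$$V_0=(s+R)*\nu+T\,b(t/T)$$
satisfies the hypotheses of Lemma~\ref{mult} with some $\kappa\ge2C_2$ depending only on $\varrho$. Indeed $(\frac\pi2|t|*\nu)''$ is $\pi$ times the density of $\nu$, and the logarithmic terms contribute $O(L/T^2)$ to $V_0''$.

Let $g_n$ be the function given by the lemma for $W=-V_0$ and $m=n$. Define $V=V_0$ on $J$, and $V(t)=C_2T\log(|t|/T)$ off $J$. For large $n$ we have
\begin{equation}\label{gn}
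c\,e^{-nV}\le g_n\le Ce^{-nV}\ \text{ on }J,\qquad g_n\le e^{-2nV}\ \text{ off }J.
\end{equation}

For a probability measure $\mu$ on $\R$, set
$$\cE(\mu)=\frac12\iint\big(S(t-t')-V(t)-V(t')\big)\,d\mu\,d\mu.$$
Put $\mu'=\mu|_J+\mu(J^c)\,\nu$, and let $F_\mu$ be the distribution function of $\mu'-\nu$.

\begin{prop}\label{energy}
We have $\cE(\nu)-\cE(\mu)\ge\frac12\|F_\mu\|_2^2+\frac12\int_{J^c}V\,d\mu$.
\end{prop}

\begin{proof}
We have $S(t-t')\le CT\log(|t|/T)$ whenever $|t|\ge\max(2T,|t'|)$. Also $S*\nu\ge-CT$ on $J$, and $V\le CT$ on $\supp\nu$. These constants do not depend on $C_1$ or $C_2$. So $\cE(\mu')-\cE(\mu)\ge\frac12\int_{J^c}V\,d\mu$ if $C_2$ is large.

Next put $\xi=\mu'-\nu$ and $F=F_\mu$. On $J$, the function $S*\nu-V=-Tb(t/T)$ is $\le0$ and vanishes on $\supp\nu$. Hence $\cE(\mu')-\cE(\nu)\le\frac12\iint S\,d\xi\,d\xi$. The kernels $\log|t|$ and $\log(1-e^{-\pi|t|})=-\sum_{m\ge1}e^{-\pi m|t|}/m$ are negative on measures of mass zero. Moreover
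$$\iint|t-t'|\,d\xi\,d\xi=-2\|F\|_2^2,\qquad\Big|\iint R\,d\xi\,d\xi\Big|\le\frac{\|F\|_1^2}{2T}\le2\|F\|_2^2 .$$
We conclude because $\pi/2-1>1/2$.
\end{proof}

\subsection{The gas}
Let $\bar g_n\ge0$ be any sequence with $\bar g_n=e^{-nV+o(n)}$ uniformly on $J$, and $\bar g_n\le e^{-nV}$ off $J$. Let $Z_n$ be the total mass of
$$\prod_j\bar g_n(t_j)\prod_{i<l}e^{S(t_i-t_l)}\,dt$$
on $\R^n$. Let $\E$ be the expectation for the normalized measure, and put $\mu_t=\frac1n\sum\delta_{t_j}$.

\begin{prop}\label{ldp}
\begin{itemize}
\item[(i)] We have $\log Z_n=n^2\cE(\nu)+o(n^2)$.
\item[(ii)] If $D$ is upper semicontinuous and bounded above, and $\mathcal C$ is a weakly closed set of measures, then
$$\limsup n^{-2}\log\E\big[e^{n^2D(\mu_t)}1_{\mathcal C}(\mu_t)\big]\le\sup_{\mathcal C}\,(D+\cE-\cE(\nu)).$$
\item[(iii)] With probability $1-o(1)$, the measure $\mu_t$ lies in any given neighbourhood of $\nu$, and all the $t_j$ lie in any given neighbourhood of $\supp\nu$.
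\end{itemize}
\end{prop}

\begin{proof}
Jensen's inequality with respect to $\nu^{\otimes n}$ gives the lower bound in (i). The kernel defining $\cE$ is upper semicontinuous and tends to $-\infty$ at infinity, and $e^{-V}$ is integrable. Truncating the kernel from below gives the usual large deviation upper bound \cite[\S2.6.1]{AGZ}. With Proposition~\ref{energy}, this proves (i) and (ii).

The same bound applies with $V$ halved off $J$, and the maximum of the energy is unchanged by Proposition~\ref{energy}. So, outside an event of probability $e^{-c_1n^2}$ with $c_1>0$, the empirical measure of $t_2,\dots,t_n$ is as close to $\nu$ as we wish, and its integral of $V1_{J^c}$ is as small as we wish.

Condition on such $t_2,\dots,t_n$, and let $\delta>0$ be small. The unnormalized density of $t_1$ is at most $e^{n(S*\nu-V+\delta)}$ on $J$, by upper semicontinuity, and at most $e^{-nV/2}$ off $J$. Its total mass is at least $e^{-\delta n}$, by Jensen's inequality with respect to $\nu$. Since $S*\nu-V<0$ on $J\smallsetminus\supp\nu$, the probability that $t_1$ leaves a neighbourhood of $\supp\nu$ is exponentially small. A union bound gives (iii).
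\end{proof}

From now on $Z_n$ and $\E$ refer to $\bar g_n=g_n$, unless we say otherwise. We need one exponential moment. Set $\ell(t)=\log(1+|t|)$ and $D(\mu)=\max_{|t|\le2T}(\ell*\nu-\ell*\mu)(t)$.

\begin{lemma}\label{moment}
For $n$ large and all $1\le j\le n$, we have $\E[e^{jnD(\mu_t)}]\le2e^{8jn}$.
\end{lemma}

\begin{proof}
Since $\ell\ge0$ and $\|\ell'\|_2=\sqrt2$, Proposition~\ref{energy} gives
$$D(\mu)\le\sqrt2\,\|F_\mu\|_2+\mu(J^c)\log(1+3T)\le4+\tfrac14(\cE(\nu)-\cE(\mu)).$$
So $D+\cE-\cE(\nu)\le-8$ on the closed set $\{D\ge8\}$. Apply Proposition~\ref{ldp}\,(ii).
\end{proof}

\section{Archimedean preliminaries and the Kuznetsov formula}\label{arch}

\subsection{Whittaker functions}
For $t\in\C^n$ and $a\in\R^n$, let $W_t(a)$ be the spherical Jacquet--Whittaker function of $\GL_n(\R)$ with parameter $it$, evaluated at $\mathrm{diag}(e^{a_j})$. We divide it by the square root of the modulus character, and multiply it by $\prod_{i<l}\Gamma_\R(1+i(t_i-t_l))$. It is entire and symmetric in $t$.

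The transform $\hat f(t)=\int f(a)W_{-t}(a)\,da$ is an isometry from $L^2(\R^n)$ onto the symmetric $L^2$ functions on $\R^n$ for the measure
$$\frac1{n!(2\pi)^n}\prod_{i<l}|\Gamma_\R(i(t_i-t_l))|^{-2}dt=\frac1{n!(2\pi)^n}\prod_{i<l}\cosh\frac{\pi(t_i-t_l)}2\,k(t_i-t_l)\,dt$$
(see \cite[Ch.~15]{Wa}, \cite{GK}). By \cite{Ha}, $W_t$ is the sum, over the permutations $\lambda$ of $it$, of the functions $M_\lambda\prod_{i<l}\Gamma_\R(\lambda_l-\lambda_i)$. Here $M_\lambda(a)=\sum_\alpha c_\alpha(\lambda)e^{(\lambda+2\alpha)\cdot a}$, where $\alpha$ runs over the nonnegative integral combinations of the simple roots $\alpha_i$, and
$$c_0=1,\qquad(\alpha\cdot\alpha+\alpha\cdot\lambda)\,c_\alpha=2\pi^2\sum_ic_{\alpha-\alpha_i}.$$
If $\Re\lambda$ is dominant, this recursion gives $|c_\alpha(\lambda)|\le c_\alpha(0)$. Hence $|M_\lambda(a)|\le M_0(a)e^{\Re\lambda\cdot a}$.

Let $\varpi_j(a)=a_1+\dots+a_j-\frac jn\sum a_i$, for $0<j<n$, be the fundamental weights.

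\begin{lemma}\label{support}
Let $\phi$ be even and entire, and satisfy \eqref{PW}. Let $h$ be symmetric of type $\tau$, with rapid decay in the real directions. Then $h(t)\prod_{i<l}\phi(t_i-t_l)=\hat f(t)$, where $f$ is supported in the set
$$\varpi_j(a)\ge j(n-j)\Big(\frac{\log Y}2-\frac{2\tau}n\Big),\qquad0<j<n .$$
\end{lemma}

\begin{proof}
By symmetry, the inversion formula reads
$$f(a)=(2\pi)^{-n}\int_{\R^n}h(t)\,M_{it}(a)\prod_{i<l}\frac{\phi(t_i-t_l)}{\Gamma_\R(i(t_i-t_l))}\,dt .$$
Move the contour to $\Re(it)=r\varpi_j$, with $r>0$. The integral is then bounded by a power of $1+r$ times
$$\exp\Big(r\varpi_j(a)-\frac r2j(n-j)\log Y+\frac{2r\tau}nj(n-j)\Big).$$
Let $r\to\infty$.
\end{proof}

\subsection{The spectral measure}
Let $\mathcal X_n$ be the set of isobaric sums $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$ of Maass forms, of total rank $n$. We write $\mathrm R(\pi)$ for the residue at $1$ of the finite $L$-function $L(s,\pi\times\pi^\vee)$. For $\mathbf m=(m_1,\dots,m_{n-1})$, let $A_\Pi(\mathbf m)$ be the usual product of Schur polynomials in the Satake parameters of $\Pi$.

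Let $U\subset\GL_n$ be the upper unipotent subgroup, and put $d_{\mathbf m}=\mathrm{diag}(m_1\cdots m_{n-1},\dots,m_{n-1},1)$. To $f\in C_c(\R^n)$ and $\mathbf m$ we attach the spherical function on $\GL_n(\A)$ which transforms under $U(\A)$ by the standard character, is given by $f$ at infinity, and is supported on $Ud_{\mathbf m}\GL_n(\mathbb Z_p)$ at each $p$. We normalize it to have the norm of $f$. Let $P_{f,\mathbf m}$ be its sum over $U(\Q)\backslash\GL_n(\Q)$, divided by $\sqrt2$.

We use the following standard description of the spectral side:
\begin{equation}\label{spec}
\langle P_{f,\mathbf m},P_{f',\mathbf m'}\rangle=\int_{\mathcal X_n}\overline{A_\Pi(\mathbf m)}A_\Pi(\mathbf m')\,\hat f(t)\overline{\hat f'(t)}\,\frac{dm_n(\Pi)}{L_\infty(1,\Pi\times\Pi^\vee)} .
\end{equation}
Here $L_\infty(1,\Pi\times\Pi^\vee)^{-1}=\prod_{i<l}\cosh\frac\pi2(t_i-t_l)$. On the twists $\pi\otimes|\det|^{iu}$ of a Maass form,
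\begin{equation}\label{cusp}
dm_n=c_n\,du/\mathrm R(\pi),\qquad|\log c_n|\le Cn .
\end{equation}
On unordered sums of $r$ Maass forms of ranks $n_1,\dots,n_r$,
\begin{equation}\label{eis}
dm_n=c_*^{\,r-1}\prod_adm_{n_a}(\pi_a)\prod_{a<b}|L(1,\pi_a\times\pi_b^\vee)|^{-2},
\end{equation}
with an absolute constant $c_*$. These formulas combine Langlands' spectral decomposition, the non-genericity of the residual spectrum \cite{MW}, and the Casselman--Shalika formula for the coefficients of Eisenstein series (see \cite{GSW}). The formula \eqref{cusp} is the Rankin--Selberg method together with Stade's formula \cite{St}.

For $\phi$ as in \eqref{PW}, put $\omega_\phi(t)=\prod_{i<l}|\phi(t_i-t_l)^2\cosh\frac\pi2(t_i-t_l)|$.

\begin{prop}\label{kuz}
Let $h$ be symmetric of type $\tau$, and nonnegative on multisets stable under conjugation. Let $a(\Pi)=\sum c_{\mathbf m}A_\Pi(\mathbf m)$ be a finite sum over indices with $2\tau+\log(m_1\cdots m_{n-1})<\frac n2\log Y$. Then
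$$\int_{\mathcal X_n}|a|^2\,h\,\omega_\phi\,dm_n=\frac{\sum|c_{\mathbf m}|^2}{n!(2\pi)^n}\int_{\R^n}h\,\omega_\phi\prod_{i<l}k(t_i-t_l)\,dt,$$
provided the right-hand side is finite.
\end{prop}

\begin{proof}
Let $H:\GL_n(\A)\to\R^n$ be the Iwasawa height. Suppose that the adelic functions attached to $(f,\mathbf m)$ and $(f',\mathbf m')$ are supported where $\varpi_j(H)>0$ for all $j$. We claim that $\langle P_{f,\mathbf m},P_{f',\mathbf m'}\rangle=\delta_{\mathbf m\mathbf m'}\langle f,f'\rangle$.

Unfold along the Bruhat decomposition. By compatibility of the characters, a Weyl element $v$ contributes only if it is block antidiagonal with identity blocks. If $v\ne1$, then for some $j$ it carries the last $j$ coordinates to the first $j$. For rational $\gamma$ in its cell, $H(\gamma g)=vH(g)+H(vu)$ with $u\in U(\A)$, and $\varpi_j(H(vu))\le0$. So $\varpi_j(H(\gamma g))\le-\varpi_{n-j}(H(g))<0$, and the cell contributes nothing. In the trivial cell only $\pm1$ contribute. This proves the claim.

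By this isometry, \eqref{spec} extends to $L^2$ functions with such supports and with $\sum a_i$ bounded. Their transforms converge for all complex $t$, since $W_t$ decays faster than any exponential on these sets.

Let $\chi$ be a real entire Schwartz function of finite type with $\chi(0)=1$, and put $\chi_\delta(t)=\prod\chi(\delta t_j)$. Apply the claim to the functions with transforms $h\chi_\delta\prod\phi$ and $\chi_\delta\prod\phi$. We have $H=a-\log d_{\mathbf m}$ on their supports, and $\varpi_j(\log d_{\mathbf m})\le\frac{j(n-j)}n\log\prod m_i$. So Lemma~\ref{support} gives the support condition for small $\delta$. This proves the formula with $h\chi_\delta^2$ in place of $h$. Let $\delta\to0$, using Fatou's lemma and then dominated convergence.
\end{proof}

\begin{lemma}\label{crude}
There is $\theta=\theta(T)>0$ such that, for all $j\ge1$, the set of $\Pi\in\mathcal X_j$ whose parameters satisfy $|\Re t|\le2T$ and $|\Im t|\le\theta$ has $m_j$-measure at most $(CT)^{j^2}$.
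\end{lemma}

\begin{proof}
Take $Y=2$ and $\phi(t)=K_{it/2}(4\pi)+iT^{-1}K'_{it/2}(4\pi)$. For real $t$, the power series of $I_{\pm it/2}$ gives
$$|\phi(t)|^2\cosh(\pi t/2)\,k(t)\le C(1+t^2/T^2).$$
The same series and the Wronskian $KI'-K'I=1/4\pi$ give $|\phi(t)|^2\cosh(\pi t/2)\ge c/T^2$ for $|t|\le4T$. By continuity, this lower bound persists near that segment.

Apply Proposition~\ref{kuz} in rank $j$ with $h=\prod\sinc(t_i/2T)^{4j}$, which has type $2j/T$. The right-hand side is at most $C^{j^2}T^j$. On the given set, $h\omega_\phi\ge c^{j^2}T^{-j(j-1)}$.
\end{proof}

\section{Rankin--Selberg $L$-functions}\label{RS}

We use the standard analytic properties of the completed function $\Lambda(s,\pi\times\pi'^\vee)$, for which see \cite{Co}. It has order one and satisfies a functional equation, and its zeros lie in $0<\Re s<1$. It has a pole on $\Re s=1$ exactly when $\pi'$ is a twist of $\pi$, and this pole is unique and simple.

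\subsection{A Gram matrix}
In this section, unless we say otherwise, all parameters satisfy $|\Re t|\le10T$ and $|\Im t|\le1/4$. Let $\pi,\pi'$ be Maass forms of ranks $a,b$. For $y>0$, consider the vector in $\ell^2$, indexed by the prime powers $q=p^k$,
$$v_\pi(y)=\big(\sqrt{y\log p}\ \lambda_\pi(q)\,q^{-(1+y)/2}\big)_q .$$
We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product. Then
\begin{equation}\label{logL}
\log|L(1+\delta,\pi\times\pi'^\vee)|=\int_\delta^\infty\langle v_\pi,v_{\pi'}\rangle\frac{dy}y .
\end{equation}
For $y\le1$, the Hadamard product gives
\begin{equation}\label{had}
\langle v_\pi,v_{\pi'}\rangle=\sum_{z}\Re\frac y{1+y-z}-\sum_\rho\Re\frac y{1+y-\rho}+O(Laby).
\end{equation}
Here $z$ runs over the poles on $\Re s=1$ and $\rho$ over the zeros, and every term of both sums is nonnegative. In particular $|v_\pi|^2\le1+CLa^2y$.

\begin{lemma}\label{basic}
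\begin{itemize}
\item[(i)] For $0<\delta\le1$, we have $\int_\delta^\infty|v_\pi||v_{\pi'}|\,dy/y\le\log(1/\delta)+C\eta Lab$.
\item[(ii)] If $\delta\le1/L(a+b)^2$ and all the zeros satisfy $|1-\rho|\ge\delta$, then $\int_0^\delta\sum_\rho\Re(1+y-\rho)^{-1}dy\le C$.
\item[(iii)] For $y\le1$, we have $\mathrm R(\pi)\le L(1+y,\pi\times\pi^\vee)\,e^{CLa^2y}$. In particular $\mathrm R(\pi)\le T^{C\eta a^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Separating the $q\le Q$ from the others gives
\begin{equation}\label{tail}
\log L(1+y,\pi\times\pi^\vee)\le\sum_{q\le Q}\frac{|\lambda_\pi(q)|^2}q+\frac{1/y+CLa^2}{\log Q}.
\end{equation}
Take $y=1/L$ and $Q=\sqrt L$, and use the Jacquet--Shalika bound $|\lambda_\pi(q)|^2\le a^2q$. The right-hand side is then at most $C\eta La^2$. By Cauchy--Schwarz, this bounds the part $y\ge1/L$ of the integral in (i). For the rest, use $|v_\pi|\le1+Ca\sqrt{Ly}$.

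In (ii) we have $\Re(1+y-\rho)^{-1}\le4\Re(1+\delta-\rho)^{-1}$ for $y\le\delta$. The sum of the right-hand sides is $O(1/\delta)$ by \eqref{had}. For (iii), integrate the bound $|v_\pi|^2-1\le CLa^2y$ against $dy/y$.
\end{proof}

\begin{lemma}\label{pairing}
Suppose that $\Lambda(s,\pi\times\pi'^\vee)$ has a zero at distance $d$ from $1$, and put $\sigma=\pi\boxplus\pi'$. The poles of $L(s,\sigma\times\sigma^\vee)$, counted with multiplicity, can be matched with distinct zeros at distance $d$. For $y\le1$ we have
$$|v_\pi+v_{\pi'}|^2\le4d/y+CL(a+b)^2y .$$
\end{lemma}

\begin{proof}
Let $\rho$ be the zero. Match the double pole at $1$ with the zeros $\rho$ and $\bar\rho$ of the two mixed factors. If $\pi'=\pi\otimes|\det|^{iu}$, there are two more poles, at $1\mp iu$. Match them with the zeros $\rho-iu$ and $\bar\rho+iu$ of the two diagonal factors. In \eqref{had}, each matched pair contributes at most $d/y$.
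\end{proof}

\subsection{Splitting an isobaric sum}
We call $\pi\boxplus\pi'\in\mathcal X_n$, with $\pi$ and $\pi'$ cuspidal, \emph{resonant} if $\Lambda(s,\pi\times\pi'^\vee)$ has a zero at distance $<n^{-10}$ from $1$.

\begin{prop}\label{split}
Let $n$ be large, and let $\Pi\in\mathcal X_n$ be neither cuspidal nor resonant. Then $\Pi=\sigma\boxplus\sigma'$ with $\sigma$ of some rank $1\le j\le n/2$, and
$$|L(1,\sigma\times\sigma'^\vee)|^{-1}\le T^{C\eta jn}.$$
\end{prop}

\begin{proof}
Write $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$, with ranks $n_a$ and vectors $v_a$. If $r=2$, apply \eqref{logL}, \eqref{had} and Lemma~\ref{basic} with $\delta=n^{-10}$.

Suppose $r\ge3$. Let $d$ be the least distance from $1$ to a zero of some $\Lambda(s,\pi_a\times\pi_b^\vee)$ with $a\ne b$. We may assume it is attained for $(a,b)=(1,2)$. We split off $\pi_1\boxplus\pi_2$. It is enough to show, for each $c\ge3$, that
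$$-\int_0^\infty\langle v_1+v_2,v_c\rangle\,\frac{dy}y\le C\eta L(n_1+n_2)n_c .$$
Put $\delta=1/L(n_1+n_2+n_c)^2$. The range $y\ge\delta$ is covered by Lemma~\ref{basic}\,(i). The range $y\le\min(d,\delta)$ is covered by \eqref{had} and Lemma~\ref{basic}\,(ii). For $d\le y\le\delta$, Lemma~\ref{pairing} gives
$$|v_1+v_2|\,|v_c|\le C\big(\sqrt{d/y}+\sqrt{y/\delta}\big),$$
whose integral against $dy/y$ is $O(1)$.
\end{proof}

\begin{lemma}\label{page}
Let $n$ be large and let $\pi$ be given. The $\pi'$ such that $\pi\boxplus\pi'\in\mathcal X_n$ is resonant lie in at most two twist classes.
\end{lemma}

\begin{proof}
Take $y=n^{-5}$. If $\pi'$ is not a twist of $\pi$, then \eqref{had} gives $\langle v_\pi,v_{\pi'}\rangle\le-1+o(1)$. Both vectors have norm at most $1+o(1)$. So two such forms $\pi',\pi''$ satisfy $\langle v_{\pi'},v_{\pi''}\rangle=1+o(1)$. By \eqref{had} this forces a pole, so $\pi''$ is a twist of $\pi'$.
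\end{proof}

\subsection{Lower bounds at the edge}
For $\Pi\in\mathcal X_n$, write $\mathcal D(s)=L(s,\Pi\times\Pi^\vee)=\sum b(m)m^{-s}$, where $b(m)\ge0$. Set
$$B(X)=\frac1{2\pi i}\int_{(3)}\mathcal D(s)X^{s-1}e^{n^2(s-1)^2}ds=\frac1{2n\sqrt\pi}\sum_m\frac{b(m)}m\,e^{-\log^2(m/X)/4n^2}.$$
We have $|\mathcal D|\le\zeta(2)^{n^2}$ on $\Re s=3$. By the functional equation, $|\mathcal D(s)|\le(T+|s|)^{Cn^2}$ on $\Re s=-2$. So there is a constant $C_3$ such that
\begin{equation}\label{BX}
B(X)=(\text{sum of the residues on }\Re s=1)+O(X^{-2})\qquad(X\ge T^{C_3n^2}).
\end{equation}
The Cauchy identity gives $b(2^{nk})\ge1$ for all $k\ge0$. Taking $X=2^{nk}$, we get for cuspidal $\pi$
\begin{equation}\label{weak}
\mathrm R(\pi)\ge T^{-Cn^2}.
\end{equation}
This argument applies to any unitary cuspidal $\pi$ of conductor $1$ whose Rankin--Selberg gamma factors $\Gamma_\R(s+\kappa)$ have $|\kappa|\le CT$.

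Put $P=e^{\sqrt n}$. We call $\Pi$ \emph{rich} if $|\lambda_\Pi(p)|\ge1/2$ for at least $P/n^2$ primes $p\in[P,2P]$.

\begin{prop}\label{rich}
Let $\Pi\in\mathcal X_n$ be rich. If $\Pi$ is cuspidal, then $\mathrm R(\Pi)\ge e^{-o(n^2)}$. If $\Pi=\pi\boxplus\pi'$ is resonant and $n$ is large, then
$$\mathrm R(\pi)\,\mathrm R(\pi')\,|L(1,\pi\times\pi'^\vee)|^2\ge T^{-C\eta n^2}.$$
\end{prop}

\begin{proof}
Let $k=\lceil C_3Ln^{3/2}\rceil$. The products $m$ of $k$ distinct primes as in the definition satisfy
$$\sum_m\frac{b(m)}m\ge\Big(\frac1{8n^2k}\Big)^k=e^{-o(n^2)}.$$
Their logarithms lie in an interval of length $k\log2$. So $B(X)\ge e^{-o(n^2)}$ for some $X$ with $T^{C_3n^2}\le X\le T^{2C_3n^2}$. In the cuspidal case we conclude by \eqref{BX}.

In the resonant case, let $d<n^{-10}$ be the least distance from $1$ to a zero of $\mathcal D$. We claim that the poles of $\mathcal D$ can be matched with distinct zeros at distance $d$. If $d$ is attained by a mixed factor, this is Lemma~\ref{pairing}. Otherwise it is attained by, say, $\Lambda(s,\pi\times\pi^\vee)$. At $y=n^{-5}$, both $v_\pi$ and $v_\pi+v_{\pi'}$ are then $o(1)$, and hence so is $\langle v_\pi,v_{\pi'}\rangle$. By \eqref{had}, the resonant zero is compensated by a pole, so $\pi'$ is a twist of $\pi$. The four factors of $\mathcal D$ are then translates of one function, and the claim follows.

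By Lemma~\ref{basic}\,(i), we have $|\mathcal D|\le T^{C\eta n^2}$ on $\Re s=1+n^{-3}$. By the Phragm\'en--Lindel\"of principle, the same bound holds on the boundary of the union of the discs of radius $n^{-3}$ around the poles. Multiplying $\mathcal D$ by $\prod(s-z)/(s-\rho)$, over the matched pairs, removes the poles. On that boundary it changes $\mathcal D$ by a factor $1+O(dn^3)$. So the sum of the residues in \eqref{BX} is at most $d\,T^{C\eta n^2}$, and therefore $d\ge T^{-C\eta n^2}$.

Finally apply \eqref{logL}, \eqref{had} and Lemma~\ref{basic} with $\delta=d$. They give $\mathrm R(\pi),\mathrm R(\pi')\ge cd$ and $|L(1,\pi\times\pi'^\vee)|\ge d\,T^{-C\eta n^2}$.
\end{proof}

\section{Proof of the main theorem}\label{main}

\subsection{Typical representations}
We use Proposition~\ref{kuz} with $\phi=\varphi$, so that $Y=2T/\pi$, and we write $\omega=\omega_\varphi$. Since $T$ is large, all multipliers of type $Cn$ are allowed, in every rank between $n/2$ and $n$. Put
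$$z_n=\int_{\mathcal X_n}\omega\prod_jg_n(t_j)\,dm_n,\qquad d\mathbf P=z_n^{-1}\,\omega\prod_jg_n(t_j)\,dm_n .$$
We have $w\le\bar w$, with equality on $[-4T,4T]$. So Propositions~\ref{kuz} and~\ref{ldp}\,(iii) give
\begin{equation}\label{zn}
z_n=(1+o(1))\,Z_n/n!(2\pi)^n .
\end{equation}
Fix $\varepsilon>0$, small in terms of $T$. We call $\Pi\in\mathcal X_n$ \emph{typical} if it is rich and $\varepsilon$-close to $\nu$.

\begin{lemma}\label{typ}
The typical representations have $\mathbf P$-measure $1-o(1)$.
\end{lemma}

\begin{proof}
By Hilbert's lemniscate theorem, there is a real polynomial $q$ with $|q|\le1/2$ on a real neighbourhood of $\supp\nu$, and $|q|\ge2$ at all complex points at distance $\ge\varepsilon$ from $\supp\nu$. Let $M=\lfloor\sqrt n\rfloor$. Let $h(t)$ be the average over $|\zeta|=1$ of
$$\prod_j\big(1+\zeta q(t_j)^M\big)\big(1+\bar\zeta q(t_j)^M\big).$$
On $\mathcal X_n$, Jensen's formula gives $h\ge\prod_j\max(1,|q(t_j)|^{2M})$. So $h\ge4^M$ whenever (a) fails. On $\R^n$ we have $h\le\prod(1+|q(t_j)|^M)^2$. Proposition~\ref{ldp}\,(iii) applies to $\bar g_n=g_n(1+|q|^M)^2$. Together with Proposition~\ref{kuz} it gives $\int h\,d\mathbf P\le1+o(1)$. This proves (a) with probability $1-o(1)$.

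The same comparison gives uniform integrability of the moments of $\mu_t$ in the gas. Hence $\int(\frac1n\sum t_j^m-\int t^md\nu)^2d\mathbf P\to0$, which gives (b).

By Proposition~\ref{kuz}, the $A_\Pi(\mathbf m)$ with $\prod m_i\le4P^2$ are orthonormal for $\mathbf P$. As $\lambda_\Pi(p^k)$ is a signed sum of $k$ of them, we get (c). For distinct primes $p,p'\in[P,2P]$ we also get
$$\int|\lambda_\Pi(p)|^2d\mathbf P=\int|\lambda_\Pi(p)\lambda_\Pi(p')|^2d\mathbf P=1,\qquad\int|\lambda_\Pi(p)|^4d\mathbf P=2 .$$
Let $N$ be the number of these primes. With probability $1-o(1)$, we have $\sum|\lambda_\Pi(p)|^2\ge N/2$ and $\sum|\lambda_\Pi(p)|^4\le nN$. By Cauchy--Schwarz, at least $N/16n$ of the primes then satisfy $|\lambda_\Pi(p)|\ge1/2$. So $\Pi$ is rich.
\end{proof}

The functions $\frac1n\log|g_n|$ are subharmonic and locally uniformly bounded above. By \eqref{gn} and the two-constants theorem,
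\begin{equation}\label{gcomplex}
|g_n(t)|\le e^{-n(V(\Re t)-o_\varepsilon(1))}\quad\text{for $t$ within $\varepsilon$ of }\supp\nu .
\end{equation}
Moreover $\log w$ is continuous near $[-3T,3T]$, and
\begin{equation}\label{identity}
\frac12\iint\log w\,d\nu\,d\nu-\int V\,d\nu=\cE(\nu)-\frac12\Sigma(\nu).
\end{equation}
By \eqref{zn} and Proposition~\ref{ldp}\,(i), we deduce that on typical representations
\begin{equation}\label{density}
d\mathbf P/dm_n\le\exp\Big(-\frac{n^2}2\big(\Sigma(\nu)-o_\varepsilon(1)\big)\Big).
\end{equation}
Note that $\Sigma(\nu)=L+O(1)$.

\subsection{The Eisenstein spectrum is negligible}
\begin{prop}\label{noeis}
The typical non-cuspidal representations have $\mathbf P$-measure $o(1)$.
\end{prop}

\begin{proof}
\emph{Resonant representations.} Consider the Maass forms of rank $j$ with parameters within $\varepsilon$ of $\supp\nu$. By Lemma~\ref{crude}, \eqref{cusp} and Lemma~\ref{basic}\,(iii), they lie in at most $T^{(1+C\eta)j^2}$ twist classes. The smaller constituent of a resonant sum has rank $j\le n/2$. By Lemma~\ref{page}, the typical resonant sums therefore come from at most $T^{(1/4+C\eta)n^2}$ pairs of twist classes.

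By \eqref{cusp}, \eqref{eis} and Proposition~\ref{rich}, each pair contributes $m_n$-measure at most $T^{C\eta n^2}$. By \eqref{density}, the total $\mathbf P$-measure is at most $T^{(C\eta-1/4)n^2}=o(1)$.

\emph{The other representations.} Fix $1\le j\le n/2$. Let $p_j$ be the measure of the typical $\Pi=\sigma\boxplus\sigma'$ which split as in Proposition~\ref{split}, with $\sigma$ of rank $j$. By \eqref{eis}, on this set
$$dm_n\le T^{C\eta jn}\,dm_j(\sigma)\,dm_{n-j}(\sigma').$$
Let $u_1,\dots,u_j$ be the real parts of the parameters of $\sigma$, and let $t_{j+1},\dots,t_n$ be the parameters of $\sigma'$. We use \eqref{gcomplex}, \eqref{beta} and the smallness of $\varepsilon$. They show that $\omega\prod g_n$ is at most
$$C^{jn}\prod_{i\le j}e^{-nV(u_i)}\prod_{i<i'\le j}w(u_i-u_{i'})\cdot\omega(\sigma')\prod_{l>j}\Big(g_n(t_l)\prod_{i\le j}\beta(u_i-t_l)\Big).$$
The last product is a multiplier of type $Cn$ in $t_{j+1},\dots,t_n$, and it is nonnegative on $\mathcal X_{n-j}$. So we may integrate over all of $\mathcal X_{n-j}$ by Proposition~\ref{kuz}. We integrate over $\sigma$ by Lemma~\ref{crude}. Using \eqref{zn} and $n!/(n-j)!\le n^j$, we obtain
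\begin{equation}\label{pj}
p_j\le C^{jn}\,T^{C\eta jn+j^2}\,\sup_uI(u)/Z_n,
\end{equation}
where $|u_i|\le T+1$ and
\begin{multline*}
I(u)=\prod_{i\le j}e^{-nV(u_i)}\prod_{i<i'\le j}\bar w(u_i-u_{i'})\\
\times\int_{\R^{n-j}}\prod_{i\le j<l}\bar w(u_i-t_l)\prod_{l>j}g_n(t_l)\prod_{j<l<l'}e^{S(t_l-t_{l'})}\,dt .
\end{multline*}

The integrand is that of $Z_n$, without the factors $k$ for the pairs meeting $\{1,\dots,j\}$. To restore them, let $t_i$ range over $[u_i,u_i+1]$ for $i\le j$. The functions $\log\bar w$ and $V|_J$ are $C$-Lipschitz. The mean of $\log k-\ell$ over any unit interval is at least $-C$. So Jensen's inequality gives
$$I(u)\le C^{jn}Z_n\,\E\Big[1_{t_1,\dots,t_j\in J}\,\exp\Big(-\sum_{i\le j,\ i<l}\ell(t_i-t_l)\Big)\Big].$$
We have $\ell*\nu\ge L-C$ on $J$. So the sum in the exponential is at least
$$n\sum_{i\le j}(\ell*\mu_t)(t_i)-\frac{j^2}2\log(1+4T)\ \ge\ jn\big(L-C-D(\mu_t)\big)-\frac{j^2}2L .$$
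Lemma~\ref{moment} now gives $I(u)\le C^{jn}T^{-jn+j^2/2}Z_n$. As $j\le n/2$, inequality \eqref{pj} becomes
$$p_j\le\big(CT^{C\eta-1/4}\big)^{jn}.$$
For large $T$, the sum over $j$ is $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
By Lemma~\ref{typ} and Proposition~\ref{noeis}, the typical Maass forms have $\mathbf P$-measure $1-o(1)$. Within one twist class they fill a set of $u$ of length at most $3T$. By \eqref{cusp}, Proposition~\ref{rich} and \eqref{density}, each class has measure at most $\exp(-\frac{n^2}2(\Sigma(\nu)-o_\varepsilon(1)))$. This proves the lower bound for $N_n(\nu,\varepsilon)$.

For the upper bound we need a multiplier which is bounded below at non-real points. Write $g_n=\sum_sf_s^2$ as in Lemma~\ref{mult}, and let $\xi_s$ be independent standard complex Gaussian variables. Let $h(t)$ be the expectation of
$$\prod_j\Big(\sum_s\xi_sf_s(t_j)\Big)\Big(\sum_s\bar\xi_sf_s(t_j)\Big).$$
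On $\mathcal X_n$ this is the expectation of $\prod_j|\sum_s\xi_sf_s(t_j)|^2$. By Jensen's inequality,
$$h(t)\ge c^n\prod_j\sum_s|f_s(t_j)|^2\ge c^n\prod_jg_n(\Re t_j).$$
On $\R^n$, H\"older's inequality gives $h\le n!\prod g_n(t_j)$. So Proposition~\ref{kuz} gives
$$\int h\,\omega\,dm_n\le\exp\big(n^2\cE(\nu)+o(n^2)\big).$$

Let $\pi$ be a Maass form which is $\varepsilon$-close to $\nu$. By \eqref{gn} and \eqref{identity}, its twists with $|u|\le\varepsilon$ satisfy
$$h\,\omega\ge\exp\Big(n^2\big(\cE(\nu)-\tfrac12\Sigma(\nu)-o_\varepsilon(1)\big)\Big).$$
Apply Lemma~\ref{basic}\,(iii) and \eqref{tail} with $y=1/n$ and $Q=1/\varepsilon$. Condition (c) gives $\log\mathrm R(\pi)\le o_\varepsilon(1)\,n^2$. By \eqref{cusp}, we conclude that
$$N_n(\nu,\varepsilon)\le\exp\Big(\frac{n^2}2\big(\Sigma(\nu)+o_\varepsilon(1)\big)\Big).\qquad\qed$$

\section{Complements: capacity and algebraic representations}\label{compl}

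\subsection{The lower bound in Theorem \ref{A}}
Given $\delta>0$, choose a smooth probability density $\varrho$, supported in the interior of $K$, with
$$\iint\log|x-y|\,\varrho(x)\varrho(y)\,dx\,dy\ge\log\capa K-\delta .$$
For large $T$ we then have $\Sigma(\nu)\ge\log(T\capa K/2\pi)-2\delta$. For small $\varepsilon$ we have $N_n(TK)\ge N_n(\nu,\varepsilon)$. Apply Theorem~\ref{B}.

\subsection{The upper bounds in Theorems \ref{A} and \ref{C}}
We treat both together. For Theorem~\ref{A}, rescale so that $K\subset[-1,1]$. For Theorem~\ref{C}, put $T=w$ and $K=[0,1]$, so that $\capa K=1/4$, and twist the representations to be unitary.

Write $L_\infty(s,\pi\times\pi'^\vee)=\prod\Gamma_\R(s+\kappa)$, with $n^2$ factors. For Maass forms, the $\kappa$ are the numbers $i(t_i-\bar t'_l)$. For algebraic $\pi$ and $\pi'=\pi$, they are nonnegative, and they can be indexed by the pairs of weights $(p_i,p_l)$ so that $\kappa\le|p_i-p_l|+1$.

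Let $A$ be an odd integer close to $\sqrt T$. As $\delta\to0$, the maximum of $\iint\log(|x-y|+\delta)\,d\mu\,d\mu$ over the probability measures on $K$ tends to $\log\capa K$. So the identity $\Gamma_\R(s+2)=\frac s{2\pi}\Gamma_\R(s)$ gives, for each $\pi$ in either family,
\begin{equation}\label{ratio}
\frac{L_\infty(A,\pi\times\pi^\vee)}{L_\infty(1,\pi\times\pi^\vee)}\le e^{(A-1)\Theta n^2/2},\qquad\Theta=\log\frac{T\capa K}{2\pi}+o_T(1),
\end{equation}
where $o_T(1)\to0$ as $T\to\infty$.

Divide the family into $e^{O(n\log n)}$ cells. For Maass forms, a cell consists of forms whose parameters are within $n^{-3}$ of those of one of them, $\pi_0$. In the algebraic case, it consists of the $\pi$ with a given $\pi_\infty=\pi_{0,\infty}$. Put $G(s)=L_\infty(s,\pi_0\times\pi_0^\vee)$. We have
\begin{equation}\label{vertical}
|G(A+i\tau)|\le G(A)\ \ (\tau\in\R),\qquad|G(A+i\tau)|\le e^{-|\tau|}G(A)\ \ (|\tau|\ge CT).
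\end{equation}
The second bound is Stirling's formula. The first follows from
$$\log\frac{|G(A+i\tau)|}{G(A)}=-\int_0^\infty(1-\cos\tau x)\,\frac{e^{-Ax}\sum_\kappa e^{-\kappa x}}{x(1-e^{-2x})}\,dx,$$
since $\sum_\kappa e^{-\kappa x}\ge0$. For Maass forms this sum is $|\sum_je^{-it_jx}|^2$.

Let $\pi,\pi'$ run over pairwise twist-inequivalent members of a cell. The root number $\epsilon$ of $\pi\times\pi'^\vee$ does not depend on the pair. The functional equation gives
\begin{multline}\label{matrix}
\delta_{\pi\pi'}\,L_\infty(1,\pi\times\pi^\vee)\,\mathrm R(\pi)\\
=\frac1{2\pi i}\int_{(A)}\big(s\,\Lambda(s,\pi\times\pi'^\vee)+\epsilon\,(s-1)\,\Lambda(s,\pi^\vee\times\pi')\big)\,ds .
\end{multline}
We approximate the matrix on the right by one of small rank. Fix $\Theta'>\Theta$, and put $M=e^{\Theta'n^2/2}$.

First truncate both Dirichlet series at $M$. Comparing with $\Re s=3$, the error in each series is at most $C^{n^2}M^{3-A}$. By the Cauchy identity, each truncated series is a sum of products of a function of $\pi$ and a function of $\pi'$. These products are indexed by the tuples with $m_1m_2^2\cdots m_n^n\le M$, and there are at most $3M$ such tuples.

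Next, for Maass forms, expand the gamma factors in the parameters of $\pi$ around those of $\pi_0$, up to total degree $n^2$. On the polydisc of radius $n^{-2}$ they are bounded by $(T+|s|)^C|G(s)|$. So the error is at most $2n^{-n^2}(T+|s|)^C|G(s)|$, and the expansion has at most $(n^2+1)^n$ terms. In the algebraic case no expansion is needed.

By \eqref{vertical}, the matrix \eqref{matrix} is therefore the sum of a matrix of rank at most $r=6M(n^2+1)^n$ and a matrix whose entries are at most $C^{n^2}M^{3-A}G(A)$, for $n$ large.

Suppose that the cell has more than $r$ members. Restrict to $\lfloor r\rfloor+1$ of them, and evaluate on a unit vector in the kernel of the first matrix. By \eqref{weak} and \eqref{ratio}, we get
$$T^{-Cn^2}\le M^{4-A}\,e^{(A-1)\Theta n^2/2}.$$
This is false once $\Theta'\ge\Theta+CL/A$ with $C$ large. For such $\Theta'$, every cell has at most $r$ members, so the family has at most $e^{\Theta'n^2/2+o(n^2)}$ members. Since $L/A\to0$ as $T\to\infty$, Theorems~\ref{A} and~\ref{C} follow. \qed

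\subsection{What remains open}
The constant $T_0$ given by our proof is large. So Theorem~\ref{A} identifies $2\pi$ as the unit of capacity in the growth rate, but it does not locate the exact point where finiteness stops. The upper bound in Theorem~\ref{B} uses condition (c), and we do not know how to remove it. Finally, the weights of algebraic representations of bounded motivic weight lie in a finite set, where the Plancherel energy is $-\infty$. Our construction therefore produces none of them, and Theorem~\ref{C} is presumably far from the truth.

\begin{thebibliography}{GSW}
\bibitem[AGZ]{AGZ} G. Anderson, A. Guionnet and O. Zeitouni, \emph{An introduction to random matrices}, Cambridge Univ. Press, 2010.
\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
\bibitem[BCG]{BCG} G. Boxer, F. Calegari and T. Gee, \emph{Cuspidal cohomology classes for $\GL_n(\mathbf Z)$}, arXiv:2309.15944.
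\bibitem[BM]{BM} F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. (2024).
\bibitem[Ch]{Ch} G. Chenevier, \emph{An automorphic generalization of the Hermite--Minkowski theorem}, Duke Math. J. 169 (2020).
\bibitem[Co]{Co} J. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, in Fields Inst. Monogr. 20, 2004.
\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[FS]{FS} M. Fekete and G. Szeg\H{o}, \emph{On algebraic equations with integral coefficients whose roots belong to a given point set}, Math. Z. 63 (1955).
\bibitem[GK]{GK} D. Goldfeld and A. Kontorovich, \emph{On the determination of the Plancherel measure for Lebedev--Whittaker transforms on $\GL(n)$}, Acta Arith. 155 (2012).
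\bibitem[GSW]{GSW} D. Goldfeld, E. Stade and M. Woodbury, \emph{The first coefficient of Langlands Eisenstein series for $\mathrm{SL}(n,\mathbb Z)$}, Acta Arith. (2024).
\bibitem[Ha]{Ha} M. Hashizume, \emph{Whittaker functions on semisimple Lie groups}, Hiroshima Math. J. 12 (1982).
\bibitem[Ja]{Ja} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, Math. Ann. 380 (2021).
\bibitem[LM]{LM} E. Lapid and W. M\"uller, \emph{Spectral asymptotics for arithmetic quotients of $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$}, arXiv:0711.2925.
\bibitem[LV]{LV} E. Lindenstrauss and A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, arXiv:math/0503724.
\bibitem[Mi]{Mi} S. D. Miller, \emph{The highest-lowest zero and other applications of positivity}, Duke Math. J. 112 (2002).
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989); \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
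\bibitem[Mu]{Mu} W. M\"uller, \emph{Weyl's law for the cuspidal spectrum of $\mathrm{SL}(n)$}, arXiv:math/0311335.
\bibitem[Pa]{Pa} S. Payne, \emph{On the Hodge and Tate conjectures for moduli spaces of curves}, arXiv:2605.20453.
\bibitem[Sm]{Sm} A. Smith, \emph{Algebraic integers with conjugates in a prescribed distribution}, Ann. of Math. 200 (2024).
\bibitem[St]{St} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\end{thebibliography}

\end{document}
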